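\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\C{{\bf C}}
\def\PP{{\bf P}}
\def\Sy{{\bf S}}
\def\cP{{\mathcal P}}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\ba{{\bf a}}
\def\br{{\bf r}}
\def\bl{{\boldsymbol\lambda}}
\def\bm{{\boldsymbol\mu}}
\def\ch{\operatorname{ch}}
\def\el{\operatorname{el}}

\begin{document}

\title{The centres of the blocks of the symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the centre of every block of a symmetric group as an
algebra, with no restriction on the prime or the defect group. For a block
of weight $w$ in characteristic $p$ it is the mod $p$ cohomology ring of
the Hilbert scheme of $w$ points on the minimal resolution of the
$A_{p-1}$ singularity. The multiplication table is that of an explicit
lattice in a second quantized Frobenius algebra. The description by
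cohomology also holds for the Hecke algebras of type $A$ at a root of unity
over any field. In all cases the centre has Loewy length $w+1$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The centre of a modular group algebra is a product of local algebras, one
for each block. To know it, one has to find the blocks and then the
multiplication in each local factor. For the symmetric group $\Sy_n$ in
characteristic $p$ the first problem is solved by Nakayama's rule: a block
is given by a $p$--core and a weight $w$. This paper solves the second.

Much is known about these local algebras. Their dimension is the number of
$p$--tuples of partitions of total size $w$. Generators go back to Farahat
and Higman and to Murphy \cite{FH,Mu}. By Enguehard's perfect isometries
\cite{E}, later lifted to derived equivalences \cite{CR}, the isomorphism
class depends only on $p$ and $w$. For $w<p$, that is for abelian defect
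groups, Rouquier \cite{R} identified it with the centre of the group algebra
of a wreath product. For $w\geq p$ that identification is no longer
available, and to our knowledge the algebra has not been described.

There is a general expectation of what the answer should be. The centres of
the blocks of parabolic category $\cO$ are cohomology rings \cite{B,St}, and
the centres of cyclotomic quiver Hecke algebras should be the cohomology
rings of quiver varieties \cite{SVV,W}. The blocks of $\Sy_n$ are algebras of
the latter kind \cite{BK}. However, the comparison theorems of \cite{SVV,W}
are proved in characteristic zero, while the symmetric groups require
characteristic $p$.

Let $X_e$ be the minimal resolution of the $A_{e-1}$ surface singularity and
$X_e^{[w]}$ its Hilbert scheme of $w$ points. Our main result is that {\em
for every field $k$ of characteristic $p$ and every block $B$ of $k\Sy_n$
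of weight $w$ there is an isomorphism of algebras}
$$
Z(B)\;\cong\;H^*(X_p^{[w]};k).
$$
Over $\Z_p$ the centre is the equivariant cohomology ring, with the
equivariant parameter set equal to $p$.

The answer can also be stated without geometry. The centre of a block of
weight one is governed by a Frobenius algebra $A$ of rank $p$. The
construction of Lehn and Sorger \cite{LS2} and Kaufmann \cite{K} produces from
it a ring $A^{[w]}$ spanned by classes of permutations with labelled cycles.
For $w<p$ the centre is a reduction of this ring. For $w\geq p$ one has to
pass to a smaller lattice first, in which class sums are partly replaced by
characters. We give a basis of this lattice, and with it a rule for all
structure constants which involves only permutations of $w$ letters.

As an application, the centre of a block of weight $w$ has Loewy length
exactly $w+1$. This and the isomorphism above remain true for the Hecke
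algebras of type $A$ at a primitive $e$--th root of unity over any field,
with $X_e$ in place of $X_p$.

The paper is organized as follows. In \S1 we construct $A^{[w]}$ and a
subring $R$, and we find many small generating sets for $R$. In \S2 we
identify $R$ with an equivariant cohomology ring, which shows that it is a
free module. In \S3 we prove the main theorem; each $p$--core turns out to
select one of the generating sets. \S4 contains the basis and an example.
Hecke algebras are treated in \S5. In \S6 we draw consequences and compare
our results with earlier work.

\section*{Notation}

We fix integers $e\geq2$ and $w\geq 0$ and put $\bar e=\{0,\dots,e-1\}$. By
$\cP$ we denote the set of $e$--tuples $\bl=(\lambda^0,\dots,\lambda^{e-1})$
of partitions of total size $w$. The content $c(\square)$ of a box is its
column index minus its row index. For a partition $\lambda$ we write
$l(\lambda)$ for the number of parts, $H_\lambda$ for the product of the hook
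lengths, $\chi^\lambda$ for the irreducible character and $z_\lambda$ for the
order of the centralizer of a permutation of type $\lambda$. If
$\sigma\in\Sy_w$ has $l$ cycles, fixed points included, then $|\sigma|=w-l$.
The variable $t$ has degree $1$, and $H^{2d}$ is placed in degree $d$.

\section{The second quantized algebra}

\subsection{Definition}
Let $\epsilon_j$, $j\in\bar e$, be the standard idempotents of $\Z[t]^e$ and
set $x_j=t\epsilon_j$. We let $A$ be the $\Z[t]$--subalgebra generated by
the $x_j$. It is graded and free with basis $1,x_1,\dots,x_{e-1}$, and
$$
x_ix_j=\delta_{ij}\,t\,x_j,\qquad x_0+\dots+x_{e-1}=t .
$$
After inverting $t$ it is a Frobenius algebra with counit
$\epsilon_j\mapsto t^{-2}$. The tensor dual to its bilinear form,
$$
\Delta=\sum_{j\in\bar e}x_j\otimes x_j,
$$
already lies in $A\otimes A$.

\subsection{Definition}
For a colouring $\gamma:\{1,\dots,w\}\to\bar e$ let $\Sy_\gamma\subset\Sy_w$
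be the group of permutations preserving $\gamma$. We work in the ring
$$
{\mathcal E}=\prod_\gamma\Z[t][\Sy_\gamma].
$$
For $a=(a_j)\in A$ and $1\leq i\leq w$ let $a^{(i)}$ be the central element
with $\gamma$--component $a_{\gamma(i)}$. For $\sigma\in\Sy_w$ let
$1_\sigma$ be the element whose $\gamma$--component is $t^{|\sigma|}\sigma$
if $\sigma\in\Sy_\gamma$ and is $0$ otherwise. We define $A\{\Sy_w\}$ to be
the span of the products $a_1^{(1)}\cdots a_w^{(w)}1_\sigma$ with
$a_1,\dots,a_w\in A$.

The element $a^{(i)}1_\sigma$ depends on $i$ only through its cycle. Thus
$A\{\Sy_w\}$ is the direct sum over all $\sigma$ of tensor powers of $A$,
with one factor for each cycle. It has a $\Z[t]$--basis of {\em labelled
permutations}, in which each cycle carries one of the labels
$1,x_1,\dots,x_{e-1}$. The degree of a labelled permutation is $w$ minus the
number of cycles labelled $1$.

\subsection{Lemma}\label{rule}
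{\em $A\{\Sy_w\}$ is a graded subring of ${\mathcal E}$. Its multiplication
is determined by the following rule for a transposition $\tau=(i\,i')$:}
\begin{equation}\label{transp}
1_\sigma1_\tau=
\begin{cases}
1_{\sigma\tau}&\text{if }|\sigma\tau|=|\sigma|+1,\\
\sum_{j\in\bar e}x_j^{(i)}x_j^{(i')}\,1_{\sigma\tau}
&\text{if }|\sigma\tau|=|\sigma|-1.
\end{cases}
\end{equation}

{\bf Proof.}
The $\gamma$--component of the left side is $t^{|\sigma|+1}\sigma\tau$ if
$\sigma\tau\in\Sy_\gamma$ and $\gamma(i)=\gamma(i')$, and is zero otherwise.
In the first case $i$ and $i'$ lie in one cycle of $\sigma\tau$, so the
second condition follows from the first. In the second case the factor
$\sum_jx_j^{(i)}x_j^{(i')}$ imposes the second condition and supplies the
missing $t^2$. This proves (\ref{transp}). By the first case, every
$1_{\sigma'}$ is the product of the $1_\tau$ along a shortest factorization
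of $\sigma'$ into transpositions. Hence all products can be computed from
(\ref{transp}), and they lie in $A\{\Sy_w\}$. \qed

\subsection{Remark}
This is the ring attached to a Frobenius algebra in \cite{LS2} and \cite{K}.
Its description through transpositions, as in (\ref{transp}), is taken from
\cite{K}. We have given the direct construction because we need the ring
over $\Z[t]$, where the counit is not defined.

\subsection{The invariants}
The group $\Sy_w$ acts on ${\mathcal E}$ and on $A\{\Sy_w\}$ by renumbering
the letters. We denote the invariants of $A\{\Sy_w\}$ by $A^{[w]}$ and put
$\bar A^{[w]}=A^{[w]}/tA^{[w]}$. The orbit sums of labelled permutations
form a $\Z[t]$--basis of $A^{[w]}$. Counting them gives
\begin{equation}\label{series}
\sum_{w,d}\operatorname{rk}(\bar A^{[w]})_d\;z^wy^d
=\prod_{m\geq1}\frac1{(1-z^my^{m-1})(1-z^my^m)^{e-1}} .
\end{equation}

An invariant element of ${\mathcal E}$ amounts to one central element of the
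group ring of $\Sy_{w_0}\times\dots\times\Sy_{w_{e-1}}$ for each
decomposition $w=\sum_j w_j$. It is determined by the scalars by which these
elements act on the irreducible representations. In this way we regard
$A^{[w]}$ as a subring of the ring $\Z[t]^{\cP}$ of functions on $\cP$.

\subsection{Definition}
For $\ba=(a_j)\in\Z^e$ set $\alpha=\sum_ja_jx_j$ and
$$
C_\ba(u)=\sum_{\sigma\in\Sy_w}u^{|\sigma|}
\prod_{i}(1+u\alpha^{(i)})\;1_\sigma\ \in A^{[w]}[u],
$$
where $i$ runs over a set of representatives of the cycles of $\sigma$. We let
$R\subset A^{[w]}$ be the $\Z[t]$--subalgebra generated by the coefficients
of all the $C_\ba$, and we put $\bar R=R/tR$.

Recall that $\sum_{\sigma\in\Sy_m}y^{m-|\sigma|}\sigma$ acts on the
irreducible representation $\lambda$ by $\prod_\square(y+c(\square))$.
Therefore, as a function on $\cP$,
\begin{equation}\label{value}
C_\ba(u)(\bl)=\prod_{j\in\bar e}\ \prod_{\square\in\lambda^j}
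\bigl(1+ut\,(a_j+c(\square))\bigr).
\end{equation}

\subsection{Lemma}\label{gens}
{\em Fix any $\br\in\Z^e$ and put
$\br^i=\br-(\epsilon_0+\dots+\epsilon_{i-1})$. Then $R$ is generated over
$\Z[t]$ by the coefficients of $C_{\br^0},\dots,C_{\br^{e-1}}$.}

{\bf Proof.}
Let $R'$ be the subalgebra they generate, and let $\theta$ be a variable.
Send $\theta^a\epsilon_j$ to the function
$\bl\mapsto\prod_{\square\in\lambda^j}(1+ut(a+c(\square)))$. This extends to
a homomorphism from the additive group $\Z[\theta^{\pm1}]^e$ to the
multiplicative group $1+u\Z[t]^{\cP}[[u]]$. It maps
$\theta^\ba:=\sum_j\theta^{a_j}\epsilon_j$ to $C_\ba(u)$, and it maps
$\theta^m\theta^\ba$ to
$$
(1+mut)^w\,C_\ba\Bigl(\frac u{1+mut}\Bigr).
$$
So the $\Z[\theta^{\pm1}]$--module $M$ spanned by
$\theta^{\br^0},\dots,\theta^{\br^{e-1}}$ is mapped into $1+uR'[[u]]$.

Now $M$ also contains $\theta^{\br^e}=\theta^{-1}\theta^{\br}$, and hence
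$$
\theta^{\br^j}-\theta^{\br^{j+1}}=\theta^{r_j}(1-\theta^{-1})\epsilon_j
\qquad\text{for all }j\in\bar e .
$$
Thus $M$ contains every vector divisible by $1-\theta$. Since
$\theta^\ba-\theta^\br$ is such a vector, $\theta^\ba\in M$ for all $\ba$,
and $R'=R$. \qed

\section{The Hilbert scheme}

A subring of $\Z[t]^\cP$ need not be free over $\Z[t]$, and need not behave
well when $t$ is specialized. For $R$ we obtain freeness from geometry.

\subsection{The surface}
The surface $X=X_e$ is toric, and its fan has the rays through $(i,1)$ for
$0\leq i\leq e$. Let $D_0,\dots,D_e$ be the corresponding divisors. The
subtorus $T=\C^*$ given by the vector $(1,0)$ has the $e$ fixed points
$P_j=D_j\cap D_{j+1}$, with tangent weights $1$ and $-1$ at each of them. The
weights of an equivariant line bundle $\cL$ at the $P_j$ form a vector
$\ba(\cL)\in\Z^e$. For $\cO(D_i)$ it is $\pm(\epsilon_{i-1}-\epsilon_i)$,
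where $\epsilon_{-1}=\epsilon_e=0$. So every vector in $\Z^e$ occurs.

The $T$--fixed points of $X^{[w]}$ are the unions of monomial subschemes
supported at the $P_j$. They are isolated, the tangent weights being plus and
minus the hook lengths, and they are indexed by $\cP$. Let $\cL^{[w]}$ be the
tautological bundle, with fibre $H^0(Z,\cL|_Z)$ at $Z$. Its weights at $\bl$ are
$a_j+c(\square)$ for $\square\in\lambda^j$, where $\ba=\ba(\cL)$. So by
(\ref{value}) its equivariant Chern polynomial restricts to $C_\ba(u)$ on the
fixed points.

\subsection{Lemma}\label{taut}
{\em $H^*(X^{[w]};\Z)$ is a free abelian group concentrated in even
cohomological degrees. As a ring it is generated by the Chern classes of the
bundles $\cL^{[w]}$, with $\cL$ an equivariant line bundle.}

{\bf Proof.}
We use the following theorem of Markman \cite{Ma}. Let $S$ be a simply
connected smooth projective surface with an effective anticanonical divisor.
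Then $H^*(S^{[w]};\Z)$ is generated by the Chern classes of the K\"unneth
factors of the universal ideal sheaf in topological $K$--theory.

Take for $S$ a smooth projective toric surface containing $X$. Its
$K$--group is spanned by equivariant line bundles, and its Euler form is
unimodular. The K\"unneth factors are therefore integral combinations of the
classes $\chi(\cL)-[\cL^{[w]}]$. This gives the generation statement for
$S^{[w]}$.

Next choose a generic one--parameter subgroup of the two--dimensional torus in
the interior of the cone spanned by $(0,1)$ and $(e,1)$. It contracts the
singular affine surface to its vertex, and $X$ is proper over that surface.
So the limit of a point of $S$ lies in $X$ if and only if the point does.
Consequently $X^{[w]}$ and its complement in $S^{[w]}$ are both unions of
Bia{\l}ynicki-Birula cells. Their Borel--Moore homology is thus free and
even. The long exact sequence and Poincar\'e duality show that
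$H^*(S^{[w]};\Z)\to H^*(X^{[w]};\Z)$ is onto. \qed

\subsection{Proposition}\label{free}
{\em
\begin{itemize}
\item[i)] $R\cong H^*_T(X^{[w]};\Z)$. It is a free graded $\Z[t]$--module of
rank $|\cP|$, and $\bar R\otimes k\cong H^*(X^{[w]};k)$ for every
commutative ring $k$.
\item[ii)] $R\otimes\Q=A^{[w]}\otimes\Q$, and $\bar R$ is a subring of finite
index in $\bar A^{[w]}$.
\end{itemize}}

{\bf Proof.}
By Lemma \ref{taut} the equivariant cohomology is free over $\Z[t]$ and
reduces to the ordinary cohomology modulo $t$. By induction on the degree it
is generated over $\Z[t]$ by the equivariant Chern classes of the
$\cL^{[w]}$. By the localization theorem, restriction to the fixed points has
torsion kernel and cokernel. Hence it is injective and the rank is $|\cP|$.
Its image is generated by the coefficients of the $C_\ba$, so it is $R$. This
proves i).

The nonzero Betti numbers of $X$ are $b_0=1$ and $b_2=e-1$. By the formula of
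G\"ottsche and Soergel \cite{GS}, the Betti numbers of $X^{[w]}$ are therefore
given by the right side of (\ref{series}). So
$R\otimes\Q\subset A^{[w]}\otimes\Q$ have the same dimension in each degree
and are equal. Finally $\bar R\to\bar A^{[w]}$ is a map of free abelian groups
of finite rank which is rationally an isomorphism. \qed

\section{Blocks of symmetric groups}

\subsection{Reminder}
We recall cores and quotients \cite[\S2.7]{JK}. To a partition $\lambda$
attach the set of beads $\beta(\lambda)=\{\lambda_i-i:i\geq1\}$. Adding a box
of content $c$ moves a bead from $c-1$ to $c$. There are unique integers $r_j$
and partitions $\lambda^j$ with
$$
\{m\in\Z:\ em+j\in\beta(\lambda)\}=r_j+\beta(\lambda^j),\qquad j\in\bar e .
$$
The tuple $\bl=(\lambda^j)$ is the $e$--quotient of $\lambda$, and its size
is the weight. The $e$--core $\kappa$ is the partition with the same vector
$\br=(r_j)$ and empty quotient. For fixed $\kappa$ and $w$ we use the bijection
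$\lambda\mapsto\bl$ to identify the partitions of core $\kappa$ and weight $w$
with $\cP$. The vectors $\br^i$ are defined from $\br$ as in Lemma \ref{gens}.

\subsection{Lemma}\label{contents}
{\em Let $i\in\bar e$. The contents of the boxes of $\lambda/\kappa$ which
are congruent to $i$ modulo $e$ are, with multiplicity, the $w$ numbers}
$$
i+e\,\bigl(r^i_j+c(\square)\bigr),\qquad j\in\bar e,\quad \square\in\lambda^j .
$$

{\bf Proof.}
Build up $\bl$ one box at a time. Adding a box of content $c$ to $\lambda^j$
moves a bead of $\lambda$ from $b-e$ to $b=e(r_j+c)+j$. This adds to
$\lambda$ a rim hook with contents $b-e+1,\dots,b$. The one congruent to $i$
is $i+e(r_j+c)$ if $i\leq j$, and $i+e(r_j-1+c)$ if $i>j$. \qed

\subsection{Theorem}\label{main}
{\em Let $e=p$ be a prime and let $B$ be a block of $\Z_p\Sy_n$ of weight $w$.
Then
$$
Z(B)\cong R\otimes_{\Z[t]}\Z_p,\qquad t\mapsto p .
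$$
For every field $k$ of characteristic $p$ we have}
$$
Z(B\otimes k)\cong\bar R\otimes k\cong H^*(X_p^{[w]};k).
$$

{\bf Proof.}
Let $\kappa$ be the core of $B$. The central characters embed $Z(B)$ into
$\Z_p^{\cP}$ as a lattice of full rank. By \cite{FH,Mu} the centre of
$\Z\Sy_n$ consists of the symmetric polynomials in the Jucys--Murphy
elements. These act on the representation $\lambda$ through the contents. So
$Z(B)$ is generated over $\Z_p$ by the coefficients of the polynomial $F$
given by
$$
F(z)(\lambda)=\prod_{\square\in\lambda}(z-c(\square)).
$$

The ring $Z(B)$ is complete and local, and $F\equiv\prod_i(z-i)^{n_i}$ modulo
its maximal ideal, where $n_i$ is the number of boxes of residue $i$. By
Hensel's lemma $F=\prod_{i\in\bar e}F_i$ with monic $F_i\in Z(B)[z]$ lifting
$(z-i)^{n_i}$. The uniqueness of this factorization over $\Z_p$ shows that
$$
F_i(z)(\lambda)=\prod_{\square\in\lambda,\ c(\square)\equiv i}(z-c(\square)).
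$$
So the coefficients of the $F_i$ also generate $Z(B)$.

Divide $F_i$ by the factors coming from the boxes of $\kappa$, which form a
monic polynomial over $\Z$, and then replace $z$ by $z+i$. Neither step
changes the algebra generated by the coefficients. By Lemma \ref{contents} the
result is
$$
\prod_{j\in\bar e}\ \prod_{\square\in\lambda^j}
\bigl(z-p\,(r^i_j+c(\square))\bigr).
$$
Up to sign its coefficients are those of $C_{\br^i}(u)$ at $t=p$. By Lemma
\ref{gens}, $Z(B)$ is therefore the image of the evaluation map
$R\otimes_{\Z[t]}\Z_p\to\Z_p^{\cP}$.

By Proposition \ref{free} the source is free of rank $|\cP|$ over $\Z_p$,
and so is $Z(B)$. Hence this surjection is an isomorphism. The centre of a
group ring is spanned by the class sums, so it commutes with extension of
scalars. Since $t=p$ becomes zero in $k$, the second statement follows. \qed

\section{The multiplication table}

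Theorem \ref{main} describes the centre by generators inside $\bar A^{[w]}$.
We now find a basis.

\subsection{Definition}
Let $\rho$ be a partition and $\bm=(\mu^1,\dots,\mu^{e-1})$ a tuple of
partitions with $|\rho|+\sum_j|\mu^j|=w$. Consider the labelled permutations
$\hat\sigma$ in which the cycles labelled $1$ have the lengths $\rho$, and
the cycles labelled $x_j$ form a permutation $\sigma_j$ of $|\mu^j|$ letters.
Summing over these, we set
$$
b_{\rho,\bm}=\sum_{\hat\sigma}
\chi^{\mu^1}(\sigma_1)\cdots\chi^{\mu^{e-1}}(\sigma_{e-1})\;\hat\sigma .
$$
This is an element of $A^{[w]}$ of degree $w-l(\rho)$. Its image in
$\bar A^{[w]}$ is denoted by $\bar b_{\rho,\bm}$. As character tables are
invertible over $\Q$, the $b_{\rho,\bm}$ form a $\Q[t]$--basis of
$A^{[w]}\otimes\Q$.

\subsection{Reminder}\label{facts}
For the rest of this section $e=p$ is a prime. Let $\Lambda$ be the ring of
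symmetric functions over $\Z_p$ and $\Lambda_\Q=\Lambda\otimes\Q$. We write
$s_\lambda$, $h_m$ and $\psi_m$ for the Schur functions, the complete functions
and the power sums. Let $\Lambda^\kappa$ be the span of the $s_\lambda$, of all
sizes, with core $\kappa$. We view $\Lambda^{\otimes p}$ as the symmetric
functions in alphabets $Y_0,\dots,Y_{p-1}$ and put
$\psi_m(Y)=\sum_j\psi_m(Y_j)$. We need three classical facts.

\begin{itemize}
\item[a)] There are signs $\delta(\lambda)$ such that the isometry
$$
\Theta:\Lambda^\kappa\to\Lambda^{\otimes p},\qquad
s_\lambda\mapsto\delta(\lambda)\prod_js_{\lambda^j}(Y_j),
$$
satisfies $\Theta(\psi_{pm}f)=\psi_m(Y)\Theta(f)$. This is the
Murnaghan--Nakayama rule read on the abacus \cite[\S\S2.4, 2.7]{JK}.
\item[b)] The hook lengths of $\lambda$ which are divisible by $p$ are $p$
times the hook lengths of the $\lambda^j$ \cite[\S2.7]{JK}.
\item[c)] Every $\Z_p$--valued function on the $p$--regular classes of $\Sy_n$
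is the restriction of a $\Z_p$--combination of ordinary characters. Indeed, the
decomposition map is onto and the Brauer character table is invertible modulo
$p$ \cite[Part III]{Se}.
\end{itemize}

\subsection{Proposition}\label{lattice}
{\em Let $B$ be a block of $\Z_p\Sy_n$ of weight $w$. The values of the
$b_{\rho,\bm}$ at $t=p$ form a $\Z_p$--basis of $Z(B)\subset\Z_p^\cP$.}

{\bf Proof.}
Let $L$ be the $\Z_p$--span of these values. We describe both $L$ and $Z(B)$ by
symmetric functions. If a central element $\sum_\sigma g(\sigma)\sigma$ of the
group algebra of $\Sy_m$ acts on $\lambda$ by $f(\lambda)$, then
\begin{equation}\label{frob}
\sum_\lambda f(\lambda)\frac{s_\lambda}{H_\lambda}
=\sum_\nu g(\nu)\frac{\psi_\nu}{z_\nu} .
\end{equation}

{\sc The lattice $L$.} For a function $f$ on $\cP$ put
$$
\ch(f)=\sum_{\bl}f(\bl)\prod_j\frac{s_{\lambda^j}(Y_j)}{H_{\lambda^j}} .
$$
Apply (\ref{frob}) to the groups $\Sy_\gamma$ and sum over all colourings
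$\gamma$. One finds that for $f\in A^{[w]}$ each labelled permutation occurring
in $f$ contributes to $\ch(f)$ its coefficient times $1/w!$ times a product over
its cycles. An $m$--cycle gives the factor $t^{m-1}\psi_m(Y)$ if its label is $1$,
and $t^m\psi_m(Y_j)$ if its label is $x_j$. There are
$w!/(z_\rho\prod_jz_{\nu^j})$ labelled permutations of type
$(\rho,\nu^1,\dots,\nu^{p-1})$. So at $t=p$ we get
\begin{equation}\label{chb}
p^{-w}\ch(b_{\rho,\bm})
=\frac{\psi_\rho(Y)}{p^{l(\rho)}z_\rho}\ \prod_{j=1}^{p-1}s_{\mu^j}(Y_j).
\end{equation}

{\sc The lattice $Z(B)$.} Let ${\mathcal C}\subset\Lambda_\Q$ be the
$\Z_p$--span of all $\psi_\nu/z_\nu$. By (\ref{frob}), a function
$f:\cP\to\Q_p$ lies in $Z(B)$ if and only if
$\sum_\lambda f(\lambda)s_\lambda/H_\lambda\in{\mathcal C}$.

Let $\pi$ be the ring endomorphism of $\Lambda_\Q$ which kills the $\psi_{pm}$
and fixes the other power sums. Let ${\mathcal D}$ be the $\Z_p$--span of the
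$\psi_{p\rho}/z_{p\rho}$. By \ref{facts} c), $\pi(\Lambda)$ is spanned by the
$\psi_\nu/z_\nu$ with no part of $\nu$ divisible by $p$. Hence
${\mathcal C}={\mathcal D}\cdot\pi(\Lambda)$.

The map $\pi$ is the orthogonal projection whose kernel is the ideal
generated by the $\psi_{pm}$. The spaces $\Lambda^\kappa_\Q$ are mutually
orthogonal and stable under the $\psi_{pm}$, so they are stable under $\pi$.
By \ref{facts} a), $\Theta$ carries $\pi$ to the orthogonal projection whose
kernel is generated by the $\psi_m(Y)$. This is the ring endomorphism
$$
\pi':\ \psi_m(Y_j)\mapsto\psi_m(Y_j)-\tfrac1p\psi_m(Y).
$$
Since $z_{p\rho}=p^{l(\rho)}z_\rho$, we obtain
\begin{equation}\label{theta}
\Theta({\mathcal C}\cap\Lambda^\kappa_\Q)
={\mathcal D}'\cdot\pi'(\Lambda^{\otimes p}),
\end{equation}
where ${\mathcal D}'$ is the ring spanned over $\Z_p$ by the
$\psi_\rho(Y)/(p^{l(\rho)}z_\rho)$.

Now put
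$$
G_j=\sum_{m\geq0}h_m(Y_j)u^m,\qquad
G=\exp\Bigl(\sum_{m\geq1}\frac{\psi_m(Y)u^m}{pm}\Bigr)
\in1+u{\mathcal D}'[[u]].
$$
Then $\pi'(G_j)=G_j/G$ and $G_0\cdots G_{p-1}=G^p$. So the ring (\ref{theta})
is generated over ${\mathcal D}'$ by the coefficients of $G_1,\dots,G_{p-1}$.
Its part of degree $w$ is therefore spanned by the elements (\ref{chb}).

{\sc Comparison.} We have shown that $L=v\cdot Z(B)$, where
$$
v(\lambda)=\delta(\lambda)\,\frac{p^w\prod_jH_{\lambda^j}}{H_\lambda}.
$$
By \ref{facts} b) all values of $v$ are units of $\Z_p$. Since
$1=b_{(1^w),\emptyset}$ lies in $L$, we have $v^{-1}\in Z(B)$. An element of the
local ring $Z(B)$ whose values are units is invertible in $Z(B)$. Hence
$L=Z(B)$. \qed

\subsection{Theorem}\label{table}
{\em Let $e=p$ be a prime and $k$ a field of characteristic $p$. The
$\bar b_{\rho,\bm}$ form a $\Z_{(p)}$--basis of $\bar R\otimes\Z_{(p)}$.
Thus their structure constants, computed from (\ref{transp}) with $t=0$, are
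$p$--integral. Their reductions modulo $p$ are structure constants for the centre
of every block of weight $w$ of a symmetric group over $k$. If $w<p$, this
centre is $\bar A^{[w]}\otimes k$.}

{\bf Proof.}
Choose a homogeneous $\Z[t]$--basis of $R$. By Proposition \ref{free} ii) we can
expand the $b_{\rho,\bm}$ in it over $\Q[t]$. When both bases are ordered by
degree, the transition matrix is block triangular, and its diagonal blocks do
not involve $t$. By Theorem \ref{main} and Proposition \ref{lattice}, its value
at $t=p$ is invertible over $\Z_p$. So the diagonal blocks are invertible over
$\Z_{(p)}$. They make up the transition matrix at $t=0$, which proves the first
claim. The statement on structure constants now follows from Theorem
\ref{main}.

For $m<p$ the character table of $\Sy_m$ is invertible over $\Z_{(p)}$. So for
$w<p$ the $\bar b_{\rho,\bm}$ span $\bar A^{[w]}\otimes\Z_{(p)}$. \qed

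\subsection{Example}
Let $p=w=2$, and write $x=x_1$ and $\tau=(1\,2)$. At $t=0$ we have $x^2=0$ and
$\Delta=2\,x\otimes x$. The basis consists of
$$
1,\qquad 1_\tau,\qquad y=x^{(1)}+x^{(2)},\qquad
b_\pm=x^{(1)}x^{(2)}\pm x^{(1)}1_\tau .
$$
The nonzero products in positive degree are
$$
1_\tau^2=y^2=b_++b_-,\qquad 1_\tau\,y=b_+-b_- .
$$
This can be checked against ${\bf F}_2\Sy_4$, which is a single block of weight
$2$. The radical of its centre has the basis $K_2$, $K_4$, $K_3$,
$1+K_{2,2}$, where $K_\nu$ is a class sum. The only nonzero products are
$K_2^2=K_4^2=K_2K_4=K_3$, as predicted.

In contrast, the radical of $\bar A^{[2]}\otimes{\bf F}_2$ has square zero. So
for $w\geq p$ one cannot in general replace $\bar R$ by $\bar A^{[w]}$.

\section{Blocks of Hecke algebras}

\subsection{Reminder}\label{hfacts}
Let ${\mathcal H}_n(q)$ be the Hecke algebra of $\Sy_n$, with generators $T_r$
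satisfying $(T_r-q)(T_r+1)=0$. We only use ground rings in which $q$ and $q-1$
are units. The Jucys--Murphy elements are $L_1=1$ and
$L_{r+1}=q^{-1}T_rL_rT_r$. Their eigenvalues are powers of $q$, and a symmetric
polynomial in them acts on the Specht module $\lambda$ by its value at the
$q^{c(\square)}$. We use the following theorems.

\begin{itemize}
\item[a)] Over any such commutative ring, the centre consists of the
symmetric polynomials in the $L_r$ \cite{FG}.
\item[b)] Over a field in which $q$ has order $e$, two Specht modules lie in the
same block if and only if they have the same $e$--core, or equivalently the same
number $n_i$ of boxes of each residue $i$ \cite{DJ}.
\item[c)] Over such a field let $\pi_{r,i}$ be the projector onto the generalized
$q^i$--eigenspace of $L_r$, and put $y_{r,i}=\pi_{r,i}\,(q^{-i}L_r-1)$. Then
${\mathcal H}_n(q)$ has a $\Z$--grading in which each $\pi_{r,i}$ has degree $0$
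and each $y_{r,i}$ has degree $2$ \cite{BK}.
\end{itemize}

By a), the centre commutes with base change from a Dedekind domain to a field.
Indeed, over a Dedekind domain it is a saturated submodule and hence a direct
summand. So the base change map is injective, and it is surjective by a).

\subsection{Theorem}\label{hecke}
{\em Let $k$ be any field, let $q\in k^*$ have order $e\geq2$, and let $B$ be a
block of ${\mathcal H}_n(q)$ of weight $w$. Then}
$$
Z(B)\cong\bar R\otimes k\cong H^*(X_e^{[w]};k).
$$

{\bf Proof.}
Let $\zeta\in\C$ be a primitive $e$--th root of unity, $W=\Z[\zeta,1/e]$, and
$K=\Q(\zeta)$. There is a homomorphism $W\to k$ with $\zeta\mapsto q$. We will
present both sides over $W$ as quotients of one polynomial ring and compare the
kernels in characteristic zero.

{\sc The two presentations.} The differences of distinct powers of $\zeta$ are
units of $W$, and $L_r^e-1$ is nilpotent. By the Chinese remainder theorem,
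$\pi_{r,i}$ is therefore a polynomial in $L_r$ over $W$, which can be chosen
independently of $r$. The block idempotent $1_B$ is the sum of the products
$\pi_{1,i_1}\cdots\pi_{n,i_n}$ in which each $i$ occurs $n_i$ times. So $B$ has a
form $B_W$ over $W$, and $Z(B)=Z(B_W)\otimes k$.

Let $P$ be the polynomial ring over $W$ on variables $g_{i,m}$ of degree $m$,
where $i\in\bar e$ and $1\leq m\leq n_i$. Put $g_{i,0}=1$. Writing $\el_m$ for
the elementary symmetric polynomials, define
$$
\phi:P\to Z(B_W),\qquad g_{i,m}\mapsto\el_m(y_{1,i},\dots,y_{n,i})\,1_B .
$$
Multiplying by each $\pi_{1,i_1}\cdots\pi_{n,i_n}$, one checks that
\begin{equation}\label{factor}
\prod_r(z-L_r)\,1_B=\prod_{i\in\bar e}\
\sum_{m=0}^{n_i}(-\zeta^i)^m\,\phi(g_{i,m})\,(z-\zeta^i)^{n_i-m}.
\end{equation}
So $\phi$ is onto by \ref{hfacts} a).

Let $\br$ be the vector attached to the core of $B$. Define
$\phi':P\to\bar R\otimes W$ by sending $g_{i,m}$ to the coefficient of $u^m$ in
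$C_{\br^i}$. It is onto by Lemma \ref{gens}, since $n_i\geq w$. Both targets are
torsion free over $W$, the second one by Proposition \ref{free}. So it suffices
to show that $\phi_K$ and $\phi'_K$ have the same kernel.

{\sc Deformation.} Let $\hat K=K[[t]]$ and $\hat q=\zeta\exp(t/e)$. Let $\hat B$
be the block of ${\mathcal H}_n(\hat q)$ over $\hat K$ which lifts $B_K$. It is
split semisimple over the field of fractions. So its centre is a complete local
subring of $\hat K^{\cP}$, and it reduces to $Z(B_K)$ modulo $t$. As in the proof
of Theorem \ref{main}, Hensel's lemma shows that $Z(\hat B)$ is generated by the
coefficients of the polynomials
$$
\hat F_i(z)=\prod_{\square\in\lambda,\ c(\square)\equiv i}
(z-\hat q^{\,c(\square)}).
$$
By Lemma \ref{contents}, the roots of $\hat F_i$ which do not come from the core
are $\hat q^{\,i}\exp(\xi)$, where $\xi$ runs through the multiset $\Xi_i$ of the
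$w$ elements $t(r^i_j+c(\square))$. So $Z(\hat B)$ is generated by the symmetric
polynomials in the $\exp(\xi)-1$, $\xi\in\Xi_i$, for the various $i$.

By Lemma \ref{gens}, the ring $\hat R=R\otimes_{\Z[t]}\hat K\subset\hat K^\cP$ is
generated by the symmetric polynomials in the $\xi\in\Xi_i$ themselves. Both
subrings are $t$--adically closed. The series for $\exp$ and $\log$ show that each
contains the power sums generating the other. Hence $Z(\hat B)=\hat R$, and
reduction modulo $t$ gives an isomorphism
$$
\iota:Z(B_K)\to\bar R\otimes K .
$$

{\sc The kernels.} By uniqueness in Hensel's lemma, $\hat F_i$ reduces to the
$i$--th factor of (\ref{factor}). Therefore $\iota\phi(g_{i,m})$ is the class of
$\el_m(\exp(\xi)-1:\xi\in\Xi_i)$. This class equals $\phi'(g_{i,m})$ plus terms
of higher degree.

The kernel of $\phi_K$ is a homogeneous ideal by \ref{hfacts} c). Let $f$ be an
element of degree $d$ in it. Then $\phi'(f)$ is the component of degree $d$ of
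$\iota\phi(f)=0$. So $\ker\phi_K\subset\ker\phi'_K$. Both kernels have codimension
$|\cP|$, and hence they are equal. \qed

\section{The structure of the centre}

\subsection{Corollary}
{\em Let $B$ be a block of weight $w$ over a field $k$, either of a symmetric
group with $e=\operatorname{char}k$, or of a Hecke algebra as in Theorem
\ref{hecke}. Let $J$ be the radical of $Z(B)$.
\begin{itemize}
\item[i)] $Z(B)$ is a graded algebra whose Hilbert series is the coefficient of
$z^w$ in (\ref{series}).
\item[ii)] $J^{w+1}=0$, and for $w\geq1$ there is a $y\in J$ with $y^w\neq0$. In
particular $Z(B)$ has Loewy length $w+1$, and in characteristic $p$ the centre
of $k\Sy_n$ has Loewy length $\lfloor n/p\rfloor+1$.
\item[iii)] $e\lfloor w/2\rfloor\leq\dim J/J^2\leq ew$.
\end{itemize}}

{\bf Proof.}
Part i) follows from Theorems \ref{main} and \ref{hecke} and Proposition
\ref{free}. It shows that $J$ is the part of positive degree and that the top
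degree is $w$. So $J^{w+1}=0$.

The curve $D_1\subset X$ is a projective line, and $D_1^{[w]}=\PP^w$ lies in
$X^{[w]}$. Let $y=c_1(\cO(D_0)^{[w]})-c_1(\cO^{[w]})$. The divisor $D_0$ meets
$D_1$ transversally in one point. So on $\PP^w$ the determinant of
$\cO^{[w]}\to\cO(D_0)^{[w]}$ is the evaluation of a binary form of degree $w$ at
that point, and $y$ restricts to the hyperplane class. Thus $y^w\neq0$ in
$H^*(X^{[w]};k)$ for every field $k$. The largest weight of a block of $k\Sy_n$
is $\lfloor n/p\rfloor$. This proves ii).

By Lemma \ref{gens}, $Z(B)$ is a quotient of a polynomial ring with $e$
generators in each of the degrees $1,\dots,w$. This gives the upper bound in
iii). In a labelled permutation of degree $d$, all but at most $2d$ letters are
fixed points labelled $1$. So in degrees $d\leq w/2$ the Hilbert series of $Z(B)$
agrees with $\prod_m(1-y^m)^{-e}$, and hence with that of the polynomial ring.
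There are thus no relations in these degrees, which gives the lower bound. \qed

\subsection{Comparison with earlier work}

The relation between class algebras and Hilbert schemes is due to Lehn and Sorger
\cite{LS1} and Vasserot \cite{V}. They identify the cohomology of
$(\C^2)^{[n]}$ with the associated graded of the centre of the group ring of
$\Sy_n$. Theorem \ref{main} concerns the modular centre itself, one block at a
time, and involves a different surface.

With complex coefficients, the equivariant cohomology of $X_e^{[w]}$ was
described through wreath products by Qin and Wang \cite{QW2}, and Proposition
\ref{free} ii) is a form of their description. The basis $\bar b_{\rho,\bm}$ has
the same shape as the integral bases they found for projective surfaces
\cite{QW1}. Here it is derived from Brauer characters instead.

For a field of characteristic zero, results of the type of Theorem \ref{hecke}
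are known through the cohomology and $K$--theory of quiver varieties; see
\cite{SVV,W,KPS}, together with Kirwan surjectivity \cite{MN}. We make no claim
to that case. Hu and Shi \cite{HS} determined generators and the dimension of the
centre over any field, also for cyclotomic Hecke algebras. What is added here is
the algebra structure in positive characteristic, the $p$--adic order, and the
multiplication table for the symmetric groups.

Finally, the proof of Theorem \ref{main} recovers Enguehard's theorem \cite{E}
that the centre depends only on the weight. A change of core changes $\br$, and
by Lemma \ref{gens} this only changes the generators of $R$.

\end{document}
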